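\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{note}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}

\title{A uniform linear bound in Waring's problem\\ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ramanujam proved that, in the ring of integers of any $p$-adic field, every sum of $k$th powers is a sum of at most $8k^5$ of them. Davidson recently reduced this to $O(k\log k)$, deduced the same bound for Waring's problem over all number fields, and left open whether the logarithm is necessary. We show that it is not: $O(k)$ powers suffice in every $p$-adic field, with an absolute implied constant. Together with Davidson's local--global theorem, this gives $G_K(k)\ll k$ uniformly in the number field $K$, which is the optimal order of magnitude. The proof rests on a study of sums of Teichm\"uller representatives in the Witt vectors of $\F_q[[t]]$.

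\medskip
\noindent\textbf{2020 Mathematics Subject Classification:} 11P05, 11D88, 11R04, 13F35.
\end{abstract}

\section{Introduction}

Waring's problem asks how many $k$th powers are needed to represent a positive integer. Its modern form concerns $G(k)$, the least number that suffices for all large integers. A counting argument shows that $G(k)\geq k+1$, and for a long time the best upper bounds were of order $k\log k$; see Br\"udern--Wooley \cite{bw}. In $2026$, Chow--Dietmann proved that $G(k)\ll k$, and Davidson \cite{dav1}, building on their method, showed that $G(k)<6.873k$.

It was Siegel \cite{si1,si2} who extended the circle method to a number field $K$. Here a new obstruction appears, since the $k$th powers need not generate the ring of integers $\co_K$. For a commutative ring $R$, let $J_k(R)$ be the additive group generated by the $k$th powers; it is a subring of $R$. One defines $G_K(k)$ as the least $s$ such that every totally positive $\nu\in J_k(\co_K)$ of sufficiently large norm is a sum of at most $s$ $k$th powers of totally positive integers of norm $\ll_{K,k,s}\N(\nu)^{1/k}$. Siegel's bound for $G_K(k)$ grows with the degree of $K$, and he raised the problem of removing this dependence.

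Part of this problem is local. Let $R$ be the ring of integers of a finite extension of $\Q_p$. We denote by $H_R(k)$ the least $s$ such that every element of $J_k(R)$ equals $x_1^k+\dots+x_s^k$ with all $x_i\in R$ and at least one $x_i$ a unit. Let $H_K(k)$ be the supremum of $H_R(k)$ over the completions $R$ of $\co_K$. Hardy--Littlewood \cite{hl} showed that $H_\Q(k)\leq 4k$, with equality when $k\geq 4$ is a power of $2$. More precise results are known for unramified rings \cite{vol} and for particular ramified ones \cite{ant,km}. When arbitrary ramification is allowed, even the existence of a bound in terms of $k$ alone is not obvious. It was proved independently by Birch \cite{bi2} and Ramanujam \cite{ram}. The work of Birch \cite{bi1} and Ramanujam gives
\begin{equation}\label{e:br}
G_K(k)\leq \max\{2^k+1,\,8k^5\}
\end{equation}
for every $K$. We refer to \cite[Section 2]{dav2} for the many intermediate bounds that depend on the degree.

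Very recently, Davidson reduced the analytic part of the problem to a linear number of variables.

\begin{theorem}[{Davidson \cite[Theorem 1.1]{dav2}}]\label{thm:dav}
For every number field $K$ and every $k\geq 3$, we have $G_K(k)\leq\max\{H_K(k),\,6.873k\}$. Moreover, there is a $k_*$, independent of $K$, such that $G_K(k)\leq\max\{H_K(k),\,6.2163k\}$ for all $k\geq k_*$.
\end{theorem}

He also proved that $H_K(k)\leq 4k+O_K(1)$ for each fixed field, and that
\[
H_K(k)\ll k\Bigl(1+\max_{p\mid k}v_p(k)\Bigr)
\]
uniformly in $K$. This yields the uniform bound $G_K(k)\ll k\log (2k)$. He obtained linear uniform bounds under restrictions on the ramification or on the exponent, for example for large $k=p^a$ with $p\geq 5$. Whether $k\log k$ is the true order in general is stated as an open problem in \cite[Section 1]{dav2}.

\medskip

In this article, we settle this problem. Our main result is the following.

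\begin{theorem}\label{main}
There are absolute constants $C,\delta>0$ with the following property. Let $R$ be the ring of integers of a finite extension of $\Q_p$ with residue field of order $q$, and let $k=\kappa p^\tau\geq 2$ with $p\nmid\kappa$. Then
\[
H_R(k)\leq 4k+2+Ck\max\{q,\kappa\}^{-\delta}.
\]
In particular, $H_R(k)\ll k$ with an absolute implied constant.
\end{theorem}

We prove this in Section \ref{S7}. Combining it with Theorem \ref{thm:dav}, we obtain the global statement.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item There is an absolute constant $C'$ such that $G_K(k)\leq C'k$ for every number field $K$ and every $k\geq 2$.
\item There is a set $\mathcal E$ of positive integers, with $O(\log x)$ elements up to $x$, such that $G_K(k)\leq 6.2163k$ for every number field $K$ and every $k\notin\mathcal E$.
\end{enumerate}
\end{corollary}

\begin{rem}
The examples over $\Q$ above show that the order $k$ is optimal in both statements. The proof of Theorem \ref{main} uses only standard facts about Witt vectors and local fields, whereas Corollary \ref{cor:main} also depends on the preprint \cite{dav2}. The constants are effective but very large, and we do not determine the best one. The norm beyond which all eligible $\nu$ are represented still depends on $K$ and $k$.
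\end{rem}

Our strategy is as follows. Modulo $p^{\tau+1}$, a $k$th power depends only on its root modulo $p$, and $R/pR$ is a quotient of $\F_q[[t]]$. Hence all ramification indices can be treated at once in the ring of Witt vectors of length $\tau+1$ over $\F_q[[t]]$. In Section \ref{S3}, we show that the sums obtained by slightly moving $k$ well-distributed points form a coset of a large subgroup. In Section \ref{S4}, we expand an arbitrary element in powers of $p$ modulo this subgroup. This leaves at most $\tau$ problems in finite $\F_p$-vector spaces.

Comparing lengths of modules shows that each of these problems costs $O(k)$ summands, and adding these costs would lose a logarithm. The main point of the paper, proved in Section \ref{S5}, is that most of the vector spaces are far smaller than this comparison suggests. The reason is multiplicative: short products of elements $[u]-1$, where $u$ is a principal unit, already vanish in the relevant quotient ring. The resulting power saving makes the costs summable, as we check in Section \ref{S6}.

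\section{Preliminaries}\label{S2}

Until the end of Section \ref{S6}, we fix a prime $p$, a power $q=p^f$, and a positive integer $\kappa$ prime to $p$. Let $A=\F_q[[t]]$, with valuation $v$, and put $U_j=1+t^jA$ for $j\geq 1$. Note that $u\mapsto u^\kappa$ is an automorphism of each group $U_j$.

\begin{note}
For $r\geq 1$, we write
\[
k_r=\kappa p^{r-1},\qquad \ell_r=\lceil\log_q k_r\rceil,\qquad h_r=\ell_r+2.
\]
The symbol $\log$ without a base is the natural logarithm. From now on, all implied constants are absolute.
\end{note}

\subsection{Witt vectors}
We recall some standard facts; see \cite{haz}. Let $W_r=W_r(A)$ be the ring of $p$-typical Witt vectors of length $r$. We denote by $[x]$ the Teichm\"uller representative and by $V$ the Verschiebung. Every element of $W_r$ is uniquely of the form $\sum_{i<r}V^i[c_i]$ with $c_i\in A$. The ideals $V^iW_r$ filter $W_r$, with $V^rW_r=0$, and for $i<r$ the map $c\mapsto V^i[c]$ is an additive isomorphism $A\to V^iW_r/V^{i+1}W_r$. Since $A$ has characteristic $p$, we have
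\begin{equation}\label{e:witt}
V^i[b]\cdot V^j[c]=V^{i+j}\bigl[b^{p^j}c^{p^i}\bigr],\qquad p\,V^i[c]=V^{i+1}[c^p].
\end{equation}
In particular, $p^{n-r}$ annihilates the kernel of the restriction map $W_n\to W_r$. The kernel $W_r(t^MA)$ of $W_r\to W_r(A/t^MA)$ consists of the vectors with all $c_i\in t^MA$.

The next lemma records the usual passage from big to $p$-typical Witt vectors.

\begin{lemma}\label{lem:theta}
There is a group homomorphism $\Theta=\Theta_{r,\kappa}$ from the multiplicative group $1+ZA[[Z]]$ to the additive group $W_r$ such that:
\begin{enumerate}
\item $\Theta(1-xZ)=[x]^\kappa$ for all $x\in A$;
\item $\Theta(\varphi)$ depends only on $\varphi$ modulo $Z^{k_r+1}$;
\item if $i<r$, $m=\kappa p^i$ and $\varphi\equiv 1-cZ^m\pmod{Z^{m+1}}$, then $\Theta(\varphi)\equiv V^i[\kappa c]\pmod{V^{i+1}W_r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\prod_{m\geq 1}(1-c_mZ^m)$ and define
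\[
\Theta(\varphi)=\sum_{d\mid\kappa}\ \sum_{i<r}d\,V^i\bigl[c_{dp^i}^{\,\kappa/d}\bigr].
\]
This makes sense over any commutative ring and is functorial. Its $j$th ghost component is $\sum_{m\mid\kappa p^j}m\,c_m^{\kappa p^j/m}$, which is the coefficient of $Z^{\kappa p^j}$ in $-Z\varphi'/\varphi$. Hence $\Theta$ is a homomorphism over torsion-free rings, and so over their quotients, including $A$. The three properties can be read off from the definition.
\end{proof}

\subsection{Well-distributed points}
Enumerate $\F_q$ as $\beta_0=0,\beta_1,\dots,\beta_{q-1}$. If $j=\sum d_iq^i$ is the base $q$ expansion of an integer $j\geq0$, put $a_j=\sum\beta_{d_i}t^i$. This is the standard sequence from the theory of integer-valued polynomials, and it is a $P$-ordering in the sense of Bhargava \cite{bha}. We have $a_i\equiv a_j\pmod{t^b}$ if and only if $i\equiv j\pmod{q^b}$.

\begin{lemma}\label{lem:points}
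Fix $0\leq j<m$. For $y\in A$ and $b\geq1$, let $N_b(y)$ be the number of $0\leq i<m$ with $i\neq j$ and $a_i\equiv y\pmod{t^b}$. Then
\[
N_b(a_j)\leq N_b(y)\qquad\text{and}\qquad N_b(a_j)\leq\lfloor (m-1)/q^b\rfloor.
\]
In particular, $\sum_{i<m,\,i\neq j}v(a_j-a_i)=\sum_{b\geq1}N_b(a_j)\leq (m-1)/(q-1)$.
\end{lemma}

\begin{proof}
Each class modulo $t^b$ contains either $\lfloor m/q^b\rfloor$ or $\lceil m/q^b\rceil$ of the points $a_0,\dots,a_{m-1}$. Thus $N_b(a_j)\leq\lceil m/q^b\rceil-1=\lfloor(m-1)/q^b\rfloor$. If $y\equiv a_j\pmod{t^b}$, then $N_b(y)=N_b(a_j)$. Otherwise, $N_b(y)\geq\lfloor m/q^b\rfloor\geq N_b(a_j)$.
\end{proof}

We will use Hensel's lemma in the following form.

\begin{lemma}\label{lem:split}
Let $h\geq1$, let $b_1,\dots,b_m\in A$ be distinct modulo $t^h$, and let $c_1,\dots,c_m\in t^hA$. Then there are $x_j\in b_j+t^hA$ such that
\[
1+\sum_{j=1}^m\frac{c_jZ}{1-b_jZ}=\prod_{j=1}^m\frac{1-x_jZ}{1-b_jZ}.
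\]
\end{lemma}

\begin{proof}
Put $X=1/Z$ and write the left-hand side as $P(X)/\prod_j(X-b_j)$, where $P$ is monic of degree $m$. Fix $j$. For $y\in t^hA$, set $S(y)=\sum_{i\neq j}c_i/(y+b_j-b_i)$. The denominators have valuation at most $h-1$. Therefore, $S(y)\in tA$, and $v(S(y)-S(y'))\geq 2-h+v(y-y')$. It follows that $y\mapsto -c_j/(1+S(y))$ is a contraction of $t^hA$. At its fixed point,
\[
P(b_j+y)=\bigl(y(1+S(y))+c_j\bigr)\prod_{i\neq j}(y+b_j-b_i)=0.
\]
So $P$ has a root in each of the $m$ disjoint sets $b_j+t^hA$, as required.
\end{proof}

\subsection{Sums of powers}
By a \emph{power} in $W_r$, we mean an element $[x]^\kappa$ with $x\in A$; note that $0$ is a power. Let $J_r\subseteq W_r$ be the additive group generated by the powers. It is a subring, and it contains $[u]$ for every $u\in U_1$. Let $J_r^+\subseteq W_r(tA)$ be the subgroup generated by the differences $[x]^\kappa-[y]^\kappa$ with $x\equiv y\pmod t$.

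The sums of $\kappa$th powers in $\F_q$ form a subfield $E$. Put $C_r=W_r(E)\subseteq W_r$, and let $g$ be the least number such that every element of $E$ is a sum of $g$ $\kappa$th powers from $\F_q$. The first assertion below is classical \cite{tor}.

\begin{lemma}\label{lem:const}
We have $g\leq\kappa$, and every element of $C_r$ is a sum of at most $2gp^{r-1}$ powers. In particular, $J_r=C_r+J_r^+$.
\end{lemma}

\begin{proof}
The non-zero sums of $j$ $\kappa$th powers form a union of cosets of $\F_q^{\times\kappa}$, and there are at most $\kappa$ cosets. These unions grow strictly with $j$ until they stabilize, so $g\leq\kappa$. Since $C_r/pC_r=E$ and $p^rC_r=0$, every element of $C_r$ can be written as $\sum_{i<r}p^is_i$, where each $s_i$ is a sum of $g$ powers $[\zeta]^\kappa$ with $\zeta\in\F_q$. This uses at most $2gp^{r-1}$ powers. Finally, $[x]^\kappa-[x(0)]^\kappa\in J_r^+$ and $[x(0)]^\kappa\in C_r$.
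\end{proof}

\section{A subgroup of short sums}\label{S3}

In this section, we show that $k_n$ powers suffice to fill a coset of a large subgroup of $J_n$. It is essential that one subgroup serves for all $r$ in (2), so that these $k_n$ summands are needed only once.

\begin{proposition}\label{prop:absorb}
Let $n\geq1$ and $k=k_n$. There are an element $\sigma\in J_n$ and a subgroup $\Lambda\subseteq J_n$ such that:
\begin{enumerate}
\item every element of $\sigma+\Lambda$ is a sum of $k$ powers;
\item $p^{n-r}([x]^\kappa-[y]^\kappa)\in\Lambda$ whenever $1\leq r\leq n$ and $v(x-y)\geq h_r$;
\item if $k\leq q$, then $J_n^+\subseteq\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $h=\max\{1,\ell_n\}$, so that $a_0,\dots,a_{k-1}$ are distinct modulo $t^h$. We work in $A[[Z]]/(Z^{k+1})$, where we consider the $A$-module
\[
\cM=\Bigl\{\sum_{j<k}\frac{c_jZ}{1-a_jZ}\ \Big|\ c_j\in t^hA\Bigr\}.
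\]
For $l\geq0$, let $D(l)=\sum_{b>l}\lfloor(k-1)/q^b\rfloor$. Then $D(l)\leq k/q^l$ and $D(h-1)=0$. We claim that, for all $c,y\in A$, $m\geq1$ and $l\geq0$,
\begin{equation}\label{e:crit}
v(c)\geq h+(m-1)l+D(l)\quad\Longrightarrow\quad\frac{cZ^m}{(1-yZ)^m}\in\cM.
\end{equation}

To see this, attach to $\psi=\sum_{s<k}\psi_sZ^{s+1}$ the linear functional $\lambda_\psi$ on polynomials of degree $<k$ over $\F_q((t))$ given by $\lambda_\psi(X^s)=\psi_s$. For $\psi=Z^m/(1-yZ)^m$, the value $\lambda_\psi(P)$ is the coefficient of $Y^{m-1}$ in $P(y+Y)$. In particular, $Z/(1-yZ)$ corresponds to evaluation at $y$. By Lagrange interpolation, every $\psi$ satisfies
\[
\psi=\sum_{j<k}\lambda_\psi(L_j)\frac{Z}{1-a_jZ},\qquad\text{where } L_j(X)=\prod_{i<k,\ i\neq j}\frac{X-a_i}{a_j-a_i}.
\]
By Gauss's lemma and Lemma \ref{lem:points}, applied to these $k$ points, the least valuation of a coefficient of $L_j(y+t^lY)$ is
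\[
\sum_{i\neq j}\min\{l,v(y-a_i)\}-\sum_{i\neq j}v(a_j-a_i)=\sum_{b=1}^{l}N_b(y)-\sum_{b\geq1}N_b(a_j)\geq -D(l).
\]
Hence the coefficient of $Y^{m-1}$ in $L_j(y+Y)$ has valuation at least $-(m-1)l-D(l)$. This proves \eqref{e:crit}.

Next, we check that $\cM$ is closed under multiplication. Let $c,c'\in t^hA$. For $i\neq j$, we have
\[
\frac{cZ}{1-a_iZ}\cdot\frac{c'Z}{1-a_jZ}=\frac{cc'}{a_i-a_j}\Bigl(\frac{Z}{1-a_iZ}-\frac{Z}{1-a_jZ}\Bigr)\in\cM,
\]
because $v(a_i-a_j)<h$. For $i=j$, we apply \eqref{e:crit} with $m=2$ and $l=h-1$. As the elements of $\cM$ are nilpotent, $1+\cM$ is a multiplicative group. By Lemma \ref{lem:theta}, we can therefore define the subgroup $\Lambda=\Theta_{n,\kappa}(1+\cM)$. Put $\sigma=\sum_{j<k}[a_j]^\kappa$. By Lemma \ref{lem:split}, every element of $\Lambda$ has the form $\sum_{j<k}[x_j]^\kappa-\sigma$. This gives $\Lambda\subseteq J_n$ and (1).

For (2), let $m=p^{n-r}=k/k_r$. Since we are in characteristic $p$,
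\begin{equation}\label{e:frob}
\Bigl(\frac{1-xZ}{1-yZ}\Bigr)^{m}=1-\frac{(x-y)^mZ^m}{(1-yZ)^m}.
\end{equation}
Take $l=\ell_r$. Then $D(l)\leq k/k_r=m$, and $h\leq l+m$ because $q^{l+m}\geq k_rm=k$. Consequently,
\[
h+(m-1)l+D(l)\leq m(l+2)=mh_r\leq v\bigl((x-y)^m\bigr).
\]
By \eqref{e:crit}, the series \eqref{e:frob} lies in $1+\cM$, and applying $\Theta$ gives (2).

If $k\leq q$, then $h=1$. In this case, \eqref{e:crit} with $m=1$ and $l=0$ shows that $(1-xZ)/(1-yZ)\in1+\cM$ whenever $x\equiv y\pmod t$. This proves (3).
\end{proof}

\section{Reduction to finite vector spaces}\label{S4}

We now describe what is left to represent once Proposition \ref{prop:absorb} and Lemma \ref{lem:const} have been used.

\begin{definition}
Let $I_r\subseteq J_r^+$ be the subgroup generated by the differences $[x]^\kappa-[y]^\kappa$ with $v(x-y)\geq h_r$, and put
\[
\cV_r=J_r/(pJ_r+C_r+I_r).
\]
Let $w_r$ be the least number such that every element of $\cV_r$ is the image of a sum of $w_r$ powers.
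\end{definition}

Multiplication by a power preserves the generators of $I_r$, so $I_r$ is an ideal of $J_r$. It contains $[u]-[u']$ whenever $u,u'\in U_1$ are congruent modulo $t^{h_r}$. The group $\cV_r$ is a finite $\F_p$-vector space with a basis consisting of images of powers. Hence
\begin{equation}\label{e:cost}
w_r\leq(p-1)\dim\cV_r,\qquad\text{and also}\quad w_r\leq\kappa\dim\cV_r\quad\text{if }q=p.
\end{equation}
For the second inequality, write a scalar $c\in\F_p$ as $\sum\zeta_i^\kappa$ with at most $\kappa$ terms. Then $c\,[x]^\kappa$ and $\sum[\zeta_ix]^\kappa$ have the same image in $\cV_r$.

\begin{proposition}\label{prop:reduce}
Let $n\geq1$ and $k=k_n$. Let $r_0$ be the largest $r\leq n$ with $k_r\leq q$, and put $r_0=1$ if there is no such $r$. Then every element of $J_n$ is a sum of at most
\[
2k+2gp^{n-1}+k\sum_{r_0<r\leq n}\frac{w_r}{k_r}
\]
powers.
\end{proposition}

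\begin{proof}
Let us first show that every $y\in J_{r_0}$ is the sum of an element of $C_{r_0}$ and $k_{r_0}$ powers. If $k_{r_0}\leq q$, apply Proposition \ref{prop:absorb} in length $r_0$, obtaining $\sigma'$ and $\Lambda'$. Then $y-\sigma'\in C_{r_0}+J_{r_0}^+\subseteq C_{r_0}+\Lambda'$, which suffices. Otherwise $r_0=1$ and $y\in J_1\subseteq E+tA$. In this case, $y-y(0)+1\in U_1$ is itself a power.

Now take $\sigma$ and $\Lambda$ from Proposition \ref{prop:absorb} in length $n$. Given $w\in J_n$, put $y_n=w-\sigma$. Suppose that $y_r\in J_n$ has been defined for some $r>r_0$. The restriction $W_n\to W_r$ maps powers onto powers and $C_n$ onto $C_r$. By the definition of $w_r$, we can therefore write
\[
y_r\equiv s_r+c_r+\iota_r+p\,y_{r-1}\pmod{V^rW_n}.
\]
Here $s_r$ is a sum of $w_r$ powers, $c_r\in C_n$, $y_{r-1}\in J_n$, and $\iota_r$ is an integral combination of differences $[x]^\kappa-[y]^\kappa$ with $v(x-y)\geq h_r$. After multiplication by $p^{n-r}$, this congruence becomes an equality in $W_n$. Moreover, $p^{n-r}\iota_r\in\Lambda$ by Proposition \ref{prop:absorb}\,(2).

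At the last step, the first paragraph gives $y_{r_0}\equiv s_{r_0}+c_{r_0}\pmod{V^{r_0}W_n}$, where $s_{r_0}$ is a sum of $k_{r_0}$ powers and $c_{r_0}\in C_n$. Altogether,
\[
w\in(\sigma+\Lambda)+C_n+\sum_{r=r_0}^np^{n-r}s_r.
\]
The first two terms require at most $k$ and $2gp^{n-1}$ powers, respectively. Since $p^{n-r}=k/k_r$, the proposition follows.
\end{proof}

\section{Two bounds for the dimension}\label{S5}

Throughout this section, we fix $r$ and write $h=h_r$. We begin by constructing elements of $I_r$ with a prescribed first non-zero coordinate. As in the Prouhet--Tarry--Escott problem, this is done by changing only the constant term of a polynomial that splits.

\begin{lemma}\label{lem:lead}
Let $0\leq i<r$ and $c\in A$. Then $V^i[c]\in I_r+V^{i+1}W_r$ in each of the following cases:
\begin{enumerate}
\item $v(c)\geq h+\kappa p^i/(q-1)$;
\item $v(c)\geq h+2p^i$.
\end{enumerate}
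\end{lemma}

\begin{proof}
Let $b_0,\dots,b_{m-1}\in A$ be distinct modulo $t^h$, put $P(X)=\prod_j(X-b_j)$, and suppose that $v(c)\geq h+\max_jv(P'(b_j))$. The partial fraction expansion of $1-c/P(X)$ has residues $-c/P'(b_j)\in t^hA$. By Lemma \ref{lem:split}, there are $x_j\equiv b_j\pmod{t^h}$ with
\begin{equation}\label{e:pte}
\prod_j\frac{1-x_jZ}{1-b_jZ}=1-\frac{c}{P(1/Z)}\equiv1-cZ^m\pmod{Z^{m+1}}.
\end{equation}

For (1), take $m=\kappa p^i\leq q^{h}$ and $b_j=a_j$. By Lemma \ref{lem:points}, $v(P'(b_j))\leq m/(q-1)$. Applying $\Theta_{r,\kappa}$ to \eqref{e:pte}, we see that $\sum_j([x_j]^\kappa-[b_j]^\kappa)\in I_r$ is congruent to $V^i[\kappa c]$ modulo $V^{i+1}W_r$. As $\kappa$ is a unit in $A$, we may replace $c$ by $c/\kappa$.

For (2), take $m=p^i\leq q^{h-1}$ and $b_j=1+ta_j$. Now $v(P'(b_j))\leq m+m/(q-1)\leq 2m$. Applying $\Theta_{r,1}$ to \eqref{e:pte}, we see that $\sum_j([x_j]-[b_j])$ is congruent to $V^i[c]$ modulo $V^{i+1}W_r$. This sum lies in $I_r$, because $x_j$ and $b_j$ are elements of $U_1$ that are congruent modulo $t^h$.
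\end{proof}

The first case of the lemma gives a bound that is useful when $k_r$ is at most a fixed power of $q$.

\begin{proposition}\label{prop:length}
We have $\dim\cV_r\leq f\bigl(rh+2k_r/(q-1)\bigr)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:const}, $\cV_r$ is a quotient of $J_r^+/I_r$, which is a subgroup of $W_r(tA)/I_r$. Filter the latter group by the images of $W_r(tA)\cap V^iW_r$. By Lemma \ref{lem:lead}\,(1), the $i$th graded piece is a quotient of $tA/t^{\theta}A$, where $\theta=\lceil h+\kappa p^i/(q-1)\rceil$. Its order is thus at most $q^{h+\kappa p^i/(q-1)}$. Taking the product over $i<r$ gives the result.
\end{proof}

The threshold in the second case of Lemma \ref{lem:lead} involves $\kappa$ only through $h$. We use it to find an ideal of the whole ring $W_r$ inside $I_r$.

\begin{lemma}\label{lem:cond}
Put $L=4r+2h$. Then $[t^L]\,W_r\subseteq I_r$.
\end{lemma}

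\begin{proof}
Let $z=[1+t]-1\in J_r$. We have $[t]=z+y$ with $y\in VW_r$. By \eqref{e:witt},
\[
z\,V^i[c]\equiv V^i\bigl[t^{p^i}c\bigr]\pmod{V^{i+1}W_r}.
\]
Put $e_i=2+\lceil h/p^i\rceil$. Then Lemma \ref{lem:lead}\,(2) gives $z^{e_i}V^iW_r\subseteq I_r+V^{i+1}W_r$. Since $zI_r\subseteq I_r$, it follows by induction that
\[
z^{e_0+\dots+e_{i}}W_r\subseteq I_r+V^{i+1}W_r\qquad(0\leq i<r).
\]
As $e_0+\dots+e_{r-1}\leq3r+2h$, we obtain $z^{3r+2h}W_r\subseteq I_r$. Finally, $y^r=0$ by \eqref{e:witt}, so $[t^L]=(z+y)^L$ is divisible by $z^{L-r}=z^{3r+2h}$ in $W_r$.
\end{proof}

We now prove the main result of this section.

\begin{proposition}\label{prop:nil}
Let $M$ and $m$ be positive integers with $M\leq h$ and
\begin{equation}\label{e:nil}
Mm\,p^{-(r-1)/m}\geq4r+2h.
\end{equation}
Put $\rho=f(h-M)$. Then
\[
\dim\cV_r\leq fh\,q^{M-1}\binom{\rho+m}{m}.
\]
\end{proposition}

\begin{proof}
We first claim that
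\begin{equation}\label{e:prod}
([u_1]-1)\cdots([u_m]-1)\in I_r\qquad\text{for all }u_1,\dots,u_m\in U_M.
\end{equation}
Each factor lies in $W_r(t^MA)$, so it is a sum of terms $V^{j}[b]$ with $v(b)\geq M$. By \eqref{e:witt}, the product is a sum of terms $V^i[c]$, where $i=i_1+\dots+i_m\leq r-1$ and
\[
v(c)\geq M\sum_{s=1}^mp^{\,i-i_s}\geq p^i\cdot Mm\,p^{-i/m}\geq p^iL.
\]
Here $L=4r+2h$, and we have used the inequality of arithmetic and geometric means together with \eqref{e:nil}. Therefore, $V^i[c]=[t^L]\,V^i[c/t^{Lp^i}]$, which lies in $I_r$ by Lemma \ref{lem:cond}. This proves \eqref{e:prod}.

It suffices to bound the dimension of the ring $J_r/(pJ_r+I_r)$. It is spanned by the powers $[x]^\kappa$ with $v(x)<h$, since all other powers lie in $I_r$. Fix a set $T$ of $q^{M-1}$ representatives for $U_1/U_M$. Each of these powers can be written as
\[
[\zeta]^\kappa\,[t^{j\kappa}]\,[u']\,[u],\qquad\zeta\in\F_q,\quad0\leq j<h,\quad u'\in T,\quad u\in U_M,
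\]
and all four factors lie in $J_r$. The first factor lies in $C_r$, and $C_r/pC_r$ has dimension at most $f$.

The finite group $U_M/U_h$ has order $p^\rho$, so it is generated by some $\gamma_1,\dots,\gamma_\rho\in U_M$. Put $z_s=[\gamma_s]-1$. Modulo $I_r$, the last factor $[u]$ is a product of non-negative powers of the elements $1+z_s$, and hence a polynomial in $z_1,\dots,z_\rho$ with integer coefficients. By \eqref{e:prod}, all monomials of degree at least $m$ lie in the ideal $I_r$. At most $\binom{\rho+m}{m}$ monomials remain. Multiplying the numbers of choices for the four factors completes the proof.
\end{proof}

\section{Sums of powers in the Witt ring}\label{S6}

In this section, we insert the two dimension bounds into Proposition \ref{prop:reduce}. Put
\[
B=10^7,\qquad\delta=\frac1{4B}.
\]

\begin{lemma}\label{lem:large}
If $k_r>q^B$, then $w_r\ll k_r^{9/10}$.
\end{lemma}

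\begin{proof}
Write $h=h_r$ and $\lambda=\log k_r$. Then $h\geq B$ and $\lambda\geq B/2$. Also, $(r-1)\log p\leq\lambda$, and so $r\leq2\lambda$. Choose
\[
M=\lceil h/2\rceil,\qquad m=\lceil\lambda/10\rceil.
\]
Since $8/h+2/\lambda\leq12/B<e^{-10}/20$, we have
\[
Mm\,p^{-(r-1)/m}\geq\frac{e^{-10}}{20}\,h\lambda\geq8\lambda+2h\geq4r+2h.
\]
Thus Proposition \ref{prop:nil} applies.

From $h\leq\log_qk_r+3$, we get $q^{M-1}\leq q\,k_r^{1/2}$. Further, $f\leq(\log_pk_r)/B$, so
\[
\rho\leq\frac{fh}{2}\leq\frac{1+3/B}{2}\log_pk_r\leq\lambda\leq10m.
\]
As $\log(11e)<3.4$, it follows that $\binom{\rho+m}{m}\leq\binom{11m}{m}\leq(11e)^m\ll k_r^{0.34}$. Finally, $(p-1)fq\leq q^3\leq k_r^{3/B}$ and $h\ll\lambda$. By \eqref{e:cost}, we obtain
\[
w_r\ll k_r^{0.84+3/B}\log k_r\ll k_r^{9/10}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:middle}
The sum of $w_r/k_r$ over all $r\geq2$ with $q<k_r\leq q^B$ is $O(q^{-1/4})$.
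\end{lemma}

\begin{proof}
Every such $r$ satisfies $r\leq Bf+1$ and $h_r\leq B+2$. In particular, the sum has $O(f)$ terms.

Suppose first that $f\geq2$. By \eqref{e:cost} and Proposition \ref{prop:length},
\[
\frac{w_r}{k_r}\leq(p-1)f\Bigl(\frac{rh_r}{k_r}+\frac2{q-1}\Bigr)\ll\frac{f^2p}{q}\leq f^2q^{-1/2}.
\]
The sum is therefore $O(f^3q^{-1/2})=O(q^{-1/4})$.

Now suppose that $q=p$. Apply Proposition \ref{prop:nil} with $M=1$ and $m=\lceil r\log p\rceil+3(4r+2h_r)$. Condition \eqref{e:nil} holds, because $p^{-(r-1)/m}\geq1/e$. We have $m\ll\log p$ and $\rho\leq B+1$, so $\dim\cV_r\ll(\log p)^{B+1}$. Since $r\geq2$, we have $k_r\geq\kappa p$. The second inequality in \eqref{e:cost} now gives
\[
\frac{w_r}{k_r}\leq\frac{\dim\cV_r}{p}\ll\frac{(\log p)^{B+1}}{p}\ll p^{-1/4},
\]
and there are $O(1)$ terms.
\end{proof}

\begin{theorem}\label{thm:witt}
Let $n\geq1$ and $k=\kappa p^{n-1}$. Every element of $J_n$ is a sum of at most
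\[
2k+2gp^{n-1}+O\bigl(k\max\{q,\kappa\}^{-\delta}\bigr)
\]
powers.
\end{theorem}

\begin{proof}
Consider the sum in Proposition \ref{prop:reduce}. Each $r$ occurring in it satisfies $r\geq2$ and $k_r>q$. The numbers $k_r>q^B$ form a geometric progression with ratio $p$ and first term at least $\max\{q,\kappa\}$. By Lemma \ref{lem:large}, they contribute $O(\max\{q,\kappa\}^{-1/10})$. If there are any other terms, then $\max\{q,\kappa\}\leq q^B$. By Lemma \ref{lem:middle}, these terms contribute $O(q^{-1/4})=O(\max\{q,\kappa\}^{-\delta})$.
\end{proof}

\section{Local and global Waring numbers}\label{S7}

We now return to characteristic zero and prove the results stated in the introduction.

\subsection{Rings of integers of local fields}
Let $R$ be as in Theorem \ref{main}, with uniformizer $\pi$ and ramification index $e$ over $\Z_p$. Let $k=\kappa p^\tau$ and $n=\tau+1$. We keep the notation $E$ and $g$ from Section \ref{S2}. Let $N$ be the integer part of the bound in Theorem \ref{thm:witt}.

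\begin{lemma}\label{lem:transfer}
Every element of $J_k(R)$ is congruent modulo $p^{\tau+1}R$ to a sum of $N$ $k$th powers.
\end{lemma}

\begin{proof}
The ring $R/pR$ is isomorphic to $\F_q[t]/(t^e)$, so it is a quotient of $A$. Recall that $x\equiv y\pmod{pR}$ implies $x^{p^j}\equiv y^{p^j}\pmod{p^{j+1}R}$. Hence the ghost map $\sum_i V^i[x_i]\mapsto\sum_ip^ix_i^{p^{\tau-i}}$ induces a ring homomorphism $W_n(R/pR)\to R/p^{\tau+1}R$. The composite $W_n(A)\to R/p^{\tau+1}R$ sends $[x]^\kappa$ to the $k$th power of any lift to $R$ of the image of $x$. It therefore maps the set of powers onto the set of $k$th powers, and $J_n$ onto the image of $J_k(R)$. Now apply Theorem \ref{thm:witt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\nu\in J_k(R)$. Since $g\leq\kappa$, we have $N\leq4k+O(k\max\{q,\kappa\}^{-\delta})$. We will use the fact that the $p$-adic logarithm identifies $1+\pi^jR$ with $\pi^jR$ for $j>e/(p-1)$.

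Suppose first that $p$ is odd or that $\tau=0$. Then every element of $1+p^{\tau+1}R$ is the $k$th power of a unit, by the logarithm in the first case and by Hensel's lemma in the second. Applying Lemma \ref{lem:transfer} to $\nu-1$, we obtain $H_R(k)\leq N+1$.

From now on, let $p=2$ and $\tau\geq1$. The logarithm shows that $1+2^{\tau+1}\pi R$ consists of $k$th powers of units. Moreover,
\[
(1+2y)^k\equiv1+2^{\tau+1}(y+y^2)\pmod{2^{\tau+2}R}.
\]
The values of $y+y^2$ on $\F_q$ form the kernel of the trace to $\F_2$. Let $\Gamma$ be the set of all $2^{\tau+1}x$ such that the residue of $x\in R$ has trace zero. Then $\Gamma$ is a subgroup of index $2$ in $2^{\tau+1}R$, and $1+\Gamma$ consists of $k$th powers of units. In particular, $\Gamma\subseteq J_k(R)$. We distinguish two cases.

\emph{Case $E\neq\F_2$.} There is a unit $\xi$ with $\xi^k\not\equiv1\pmod\pi$. By the non-degeneracy of the trace form, $\xi^k\Gamma\neq\Gamma$, and so $\Gamma+\xi^k\Gamma=2^{\tau+1}R$. Applying Lemma \ref{lem:transfer} to $\nu-1-\xi^k$, we can write $\nu$ as a sum of $N$ $k$th powers, an element of $1+\Gamma$, and an element of $\xi^k(1+\Gamma)$. Thus $H_R(k)\leq N+2$.

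\emph{Case $E=\F_2$.} Here $g=1$ and $(q-1)\mid\kappa$, so that $\max\{q,\kappa\}\leq2\kappa$. Consider the finite group $\mathcal G=J_k(R)/\Gamma$ and its subgroup $\Delta=(J_k(R)\cap2^{\tau+1}R)/\Gamma$, which has order at most $2$. Let $S_j\subseteq\mathcal G$ be the set of classes of sums of $j$ $k$th powers. Then $S_j\subseteq S_{j+1}$, and $S_N+\Delta=\mathcal G$ by Lemma \ref{lem:transfer}.

We claim that $S_{2N+1}=\mathcal G$. If $S_{N+1}$ contains a coset $s+\Delta$, then $S_{2N+1}\supseteq S_N+s+\Delta=\mathcal G$. Otherwise, $S_{N+1}$ meets each coset of $\Delta$ in at most one element. As $S_N$ meets every coset, this forces $S_{N+1}=S_N$. Then $S_N$ is stable under adding $k$th powers, so it is the whole finite group $\mathcal G$. This proves the claim.

It follows that $\nu$ is a sum of $2N+1$ $k$th powers and an element of $1+\Gamma$. Therefore,
\[
H_R(k)\leq2N+2\leq4k+2+\frac{4k}{\kappa}+O\bigl(k\max\{q,\kappa\}^{-\delta}\bigr).
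\]
The term $4k/\kappa$ is absorbed by the error term, and the proof is complete.
\end{proof}

\subsection{Number fields}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{main}, $H_K(k)\leq(C+5)k$ for every $K$ and every $k\geq2$. Now (1) follows from Theorem \ref{thm:dav} for $k\geq3$, and from \eqref{e:br} for $k=2$.

For (2), choose $Q$ with $CQ^{-\delta}\leq1$. Let $\mathcal E$ consist of the positive integers $k<\max\{3,k_*\}$ together with all $\kappa p^\tau$, where $\kappa<Q$, $p<Q$ is a prime, and $\tau\geq0$. This set has $O(\log x)$ elements up to $x$. If $k\notin\mathcal E$, then $\max\{q,\kappa\}\geq Q$ at every completion of every number field. Hence $H_K(k)\leq5k+2\leq6k$, and Theorem \ref{thm:dav} gives $G_K(k)\leq6.2163k$.
\end{proof}

Let us finish with two consequences in which no condition on the norm appears.

\begin{corollary}
Let $K$ be a number field, $k\geq2$, and $\nu\in J_k(\co_K)$. Then $\nu=x_1^k+\dots+x_s^k-y^k$ for some $x_i,y\in\co_K$ and $s\leq C'k$. If $K$ is totally imaginary, then $\nu$ is a sum of at most $C'k+1$ $k$th powers of elements of $\co_K$.
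\end{corollary}

\begin{proof}
For a large positive rational integer $y$, the element $\nu+y^k\in J_k(\co_K)$ is totally positive and has large norm. If $K$ has no real embedding, the same holds for $\nu-y^k$. Both assertions follow from Corollary \ref{cor:main}\,(1).
\end{proof}

\end{document}
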